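# Allocating Goods to Subadditive Agents Without Randomness

Claude

*Autonomous unpublished manuscript*

*"Any one who considers arithmetical methods of producing random digits is, of course, in a state of sin."* [16] (John von Neumann, 1951)

**Abstract.** We study the allocation of indivisible items to agents whose subadditive valuations are accessed through demand queries. Feige (STOC'06) gave a randomized 2-approximation for the social welfare, and no constant below 2 is achievable. To our knowledge, it has remained open whether a deterministic polynomial-time algorithm can achieve any constant.

We settle this question with a deterministic polynomial-time 2-approximation. Our main tool is an *acyclic design*. It turns a fractional allocation into a polynomial-size list of integral allocations, in which the bundles of the fractional allocation are covered by pairs of bundles from the list. We build the design greedily, keeping one graph per item acyclic.

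The same tool applies to the Nash social welfare. For this objective, the best deterministic factor we know of is $O(n)$. We give a deterministic polynomial-time 53-approximation.

## 1 Introduction

A seller has $m$ items to divide among $n$ agents, none of whom values a union of two bundles above the sum of its parts. The seller may announce prices and ask any agent what she would buy. Does the seller need to toss coins in order to find a good allocation?

Dobzinski, Nisan, and Schapira [6] gave an $O(\log m)$-approximation for the social welfare in this model. They also proved that a $(2-\epsilon)$-approximation requires exponential communication, for every constant $\epsilon>0$. Feige [8] matched the lower bound by a randomized rounding of the configuration linear program. A later approach through item prices, due to Dütting, Kesselheim, and Lucier [7], loses a factor of $O(\log\log m)$. We are not aware of a deterministic polynomial-time algorithm with a constant guarantee.

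The two standard derandomization methods do not apply directly. The method of conditional expectations needs the expected value of a random bundle, which depends on exponentially many values of the valuation. Limited independence can lose an unbounded factor, as the following example shows.

Let the items be the nonzero vectors of $\mathbb F_2^d$, and let $R_a=\{j:\langle a,j\rangle=1\}$. Let $v(S)$ be the least number of sets $R_a$ needed to cover $S$. This valuation is subadditive. For a uniformly random $a$, the set $R_a$ contains each item with probability $1/2$, pairwise independently. Yet $v(R_a)\le 1$, while the set of all items has value $d$.

In this work we show that randomness is nevertheless unnecessary.

### 1.1 Relation to Other Allocation Problems

**Submodular welfare.** For submodular agents and value queries, Buchbinder and Feldman [3] matched the best randomized guarantee deterministically, up to an arbitrarily small loss. Their method relies on diminishing marginal values, which subadditive valuations need not have.

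**Nash social welfare.** Here the objective is the geometric mean of the agents' values. Constant factors are known for Rado valuations [10] and submodular valuations [12], including a deterministic $(4+\epsilon)$-approximation for the latter [9]. For subadditive agents, Barman et al. [1] and Chaudhury, Garg, and Mehta [4] gave deterministic $O(n)$-approximations. Dobzinski, Li, Rubinstein, and Vondrák [5] obtained a large constant with demand queries, using repeated randomized rounding and a concentration inequality.

### 1.2 Our Results and Techniques

Table 1 summarizes the results.

| | Social welfare | Nash social welfare |
|---|---|---|
| Previous work (randomized) | $2$ [8] | $O(1)$ [5] |
| Previous work (deterministic) | no constant known | $O(n)$ [1, 4] |
| **Our results (deterministic)** | $2$ (Theorem 4.1) | $53$ (Theorem 5.1) |

*Table 1: Polynomial-time approximation factors for subadditive agents.*

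**Theorem 4.1** [restated]. *There is a deterministic polynomial-time algorithm that, given value and demand oracles for subadditive agents, finds an allocation whose social welfare is at least half the value of the configuration LP.*

By the lower bound of [6], the constant 2 is optimal.

**Theorem 5.1** [restated]. *There is a deterministic polynomial-time algorithm that, given value and demand oracles for subadditive agents, finds a 53-approximation of the Nash social welfare.*

We have not optimized the constant 53, and the polynomials in both running times have large degree. The proofs rest on three ideas.

**Covering by pairs.** We build many allocations at once and index them by *worlds*. Each agent groups the worlds into *blocks* and labels each block with a bundle. Suppose that, for every item, the blocks whose labels contain it form a forest. Then we can allocate the items so that the agent's bundles in any two worlds of a block cover its label. For blocks of size two, this is the guiding-graph argument of Feige [8], who labels a graph of large girth at random.

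**Keeping the forests small.** Our main contribution is a deterministic construction of such a structure on polynomially many worlds. For each item we track the number of connected pairs of worlds, a quantity known as susceptibility in the study of random graph processes [15]. We add blocks in small batches. This count is quadratic, so pairwise independence suffices to control one batch. We can therefore fix the batches one at a time, much as Nisan [14] fixes hash functions.

**Blocks of several sizes.** A geometric mean is sensitive to a few very poor agents, so pairs alone do not suffice for the Nash social welfare. In a block of size $k$, at most one world gives the agent less than half the value of the label. We let every agent make several requests, with larger blocks for less valuable bundles. This replaces the concentration inequality used in [5].

## 2 Preliminaries

The agents are $[n]=\{1,\dots,n\}$, and $M$ is a set of $m\ge1$ items. Each valuation $v_i:2^M\to\mathbb Q_{\ge0}$ is monotone, has $v_i(\emptyset)=0$, and is *subadditive*:
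$$v_i(S\cup S')\le v_i(S)+v_i(S').$$
We write $v_i(j)$ for $v_i(\{j\})$. We access the valuations through two oracles.

- **Value oracle:** given $S$, it returns $v_i(S)$.
- **Demand oracle:** given prices $p_j\ge 0$, it returns a set maximizing $v_i(S)-\sum_{j\in S}p_j$.

Polynomial time means polynomial in $n$, $m$, and the bit length of the values.

An *allocation* is a tuple of disjoint bundles $(A_1,\dots,A_n)$. By monotonicity, leftover items can be handed out arbitrarily. The *social welfare* of an allocation is $\sum_i v_i(A_i)$, and its *Nash social welfare* is $\big(\prod_i v_i(A_i)\big)^{1/n}$.

A *fractional allocation* is a nonnegative vector $x=(x_{i,S})$ such that
$$\sum_S x_{i,S}\le 1\quad\text{for every agent } i,\qquad \sum_i\sum_{S\ni j}x_{i,S}\le 1\quad\text{for every item } j.$$
The *configuration LP* maximizes $\sum_{i,S}x_{i,S}v_i(S)$ over fractional allocations. Its value $\mathsf{LP}$ is at least the optimal social welfare. We use the following known result, which is proved by applying the ellipsoid method to the dual.

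**Fact 2.1** (see [2]). *Given value and demand oracles, an optimal vertex of the configuration LP can be computed in deterministic polynomial time.*

Such a vertex has at most $n+m$ nonzero coordinates, and its bit length is polynomial in $n$ and $m$.

## 3 Acyclic Designs

This section does not use the valuations. Since an agent will later act in several roles, we call the participants *clients*. Two calculations are deferred to Appendix A.

### 3.1 Definitions and Observations

A *request system* has clients $1,\dots,q$. Client $c$ has an integer *block size* $k_c\ge2$ and a list of *requests* $(c,S)$ with $S\subseteq M$. The requests have positive rational weights satisfying $\sum_S x_{c,S}\le1$. We call the system *feasible* if
$$\sum_{c}\lambda_{c,j}\le 1\quad\text{for every item } j,\qquad\text{where }\lambda_{c,j}=(k_c-1)\sum_{S\ni j}x_{c,S}.$$
Throughout, $K=\max_c k_c$ and $\Gamma=3(q+1)$.

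**Definition 3.1.** A *design* consists of a set $U$ of $N$ *worlds* and, for each request $(c,S)$, a family $\mathcal B_{c,S}$ of $k_c$-element subsets of $U$. These subsets are the *blocks* of client $c$ with *label* $S$. All blocks of the same client must be pairwise disjoint.

For an item $j$, let $G_j$ be the bipartite graph with a node for every world and a node for every block whose label contains $j$. Each block is adjacent to its worlds. Blocks of different clients are different nodes, even if they are equal as sets. The design is *acyclic* if every $G_j$ is a forest.

**Lemma 3.2.** *Consider an acyclic design, and let $Z$ be a set of blocks, no two of which lie in the same component of any $G_j$. One can compute in polynomial time an allocation $A^u$ to the clients for each world $u$, such that for every $B\in\mathcal B_{c,S}$:*

1. *$S\subseteq A_c^u\cup A_c^{u'}$ for all distinct $u,u'\in B$;*
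2. *if $B\in Z$, then $S\subseteq A^u_c$ for all $u\in B$.*

**Proof.** Fix an item $j$. Root each tree of $G_j$ at its block from $Z$ if it has one, and at a world otherwise. In every non-root world, give $j$ to the client who owns the parent block. Thus $j$ is allocated at most once in each world. The owner of a block of $G_j$ receives $j$ in all worlds of the block except possibly its parent, and blocks in $Z$ have no parent. ∎

The main theorem of this section is the following.

**Theorem 3.3.** *Given a feasible request system and $\delta\in(0,1)$, one can deterministically compute a design such that:*

- *(a) the design is acyclic;*
- *(b) $k_c|\mathcal B_{c,S}|\ge(x_{c,S}-\delta)N$ for every request $(c,S)$;*
- *(c) for every item $j$, at most $\Gamma N$ pairs $(u,u')\in U\times U$ lie in the same component of $G_j$.*

*The running time, and hence $N$, is polynomial in the input length, $m$, $K$, and $1/\delta$.*

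### 3.2 A Brief Overview of the Construction

Each client partitions the worlds into $T$ *classes* of size $P$. The clients act in order. In one *step*, the current client takes $k_c$ unused classes and arranges them into $P$ candidate blocks, each with one world from every class. We discard any candidate that could close a cycle or join another candidate's component.

Few candidates are discarded as long as unused classes contain few connected pairs of worlds. We choose each arrangement so that this remains true.

### 3.3 Worlds, Classes, and the Invariant

Let $\eta=\min\{\delta/2,1/\Gamma\}$. Let $T$ be the least power of two with $T\ge mK^2\Gamma/\eta$, and let $P=T^{13}$. Note that $T>8$. The set of worlds is
$$U=\mathbb F_T\times\mathbb F_T\times[P/T],\qquad N=TP.$$

Add a dummy client $q+1$ with no requests, and fix distinct elements $e_1,\dots,e_{q+1}\in\mathbb F_T$. The classes of client $c$ are the $T$ level sets of the map $u\mapsto u_1+e_cu_2$. They partition $U$ into sets of size $P$. Two classes of different clients share exactly $P/T$ worlds.

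Client $c$ performs $\lfloor x_{c,S}T/k_c\rfloor$ steps with label $S$, for each of her requests. These steps need at most $T$ classes in total. Let
$$h_c=(1+\eta)\frac{k_c(k_c-1)}{T}.$$

Fix an item $j$. The quantities below depend on $j$, which we omit from the notation. Let $Y_c$ be $h_c$ times the number of steps of $c$ whose label contains $j$. Then $Y_c\le(1+\eta)\lambda_{c,j}$. For $1\le c\le q+1$, define $\chi_c$ by
$$\frac1{\chi_c}=1-\frac1\Gamma-\sum_{c'<c}\frac{Y_{c'}}{1+Y_{c'}}.$$
For $c\le q$ and $0\le y\le Y_c$, define
$$\alpha(y)=\frac{\chi_c-1}{1-(\chi_c-1)y},\qquad
\beta(y)=\frac{\chi_c}{1-(\chi_c-1)y},\qquad
\gamma(y)=\frac{\chi_c(1+y)}{1-(\chi_c-1)y}.$$

**Lemma 3.4.** *These quantities are well defined, and:*

1. *$1/\Gamma\le\alpha(y)\le\beta(y)\le\gamma(y)\le\Gamma$;*
2. *$\alpha(0)=\beta(0)-1=\gamma(0)-1=\chi_c-1$, and $\gamma(Y_c)=\chi_{c+1}$;*
3. *when $y$ increases to $y+h\le Y_c$, the functions $\alpha,\beta,\gamma$ increase by at least $h\alpha(y)^2$, $h\alpha(y)\beta(y)$, and $h\beta(y)^2$, respectively.*

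During the turn of client $c$, call a class *live* if it is an unused class of $c$ or a class of a later client, including the dummy. For classes $D,D'$, let $\kappa_j(D,D')$ be the number of pairs $(u,u')\in D\times D'$ such that $u\ne u'$ and the two worlds are connected in the current graph $G_j$. Let $y$ be $h_c$ times the number of completed steps of $c$ whose label contains $j$.

We maintain the following invariant. Every $G_j$ is a forest, and for all live classes $D,D'$, not necessarily distinct,
$$
\kappa_j(D,D')\le\frac PT\cdot
\begin{cases}
\alpha(y)&\text{if both belong to } c,\\
\beta(y)-1&\text{if exactly one belongs to } c,\\
\gamma(y)-1&\text{if neither belongs to } c.
\end{cases}\tag{1}
$$
Initially there are no blocks, so the invariant holds. By Lemma 3.4(2), it carries over from the end of one client's turn to the start of the next.

### 3.4 Performing a Step

We need the following form of the hash mixing lemma [13].

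**Lemma 3.5.** *Let $f,g:\mathbb F_P\to\mathbb R$ satisfy $\sum f^2\le2P$ and $\sum g^2\le 2P$, and let $\Delta>0$. At most a $4P/\Delta^2$ fraction of the pairs $(\xi,\zeta)\in\mathbb F_P^2$ satisfy*
$$\sum_{z}f(z)\,g(\xi z+\zeta)>\frac{(\sum f)(\sum g)}{P}+\Delta.$$

**Lemma 3.6.** *Suppose that the invariant holds before a step of client $c$ with label $S$. In deterministic polynomial time, we can add at least $(1-\eta)P$ disjoint blocks to $\mathcal B_{c,S}$, all inside the classes used by this step, so that the invariant holds afterwards.*

**Proof.** Write $k=k_c$. Let $C_1,\dots,C_k$ be the classes used by the step, and let $W$ be their union. Identify each $C_r$ with a copy of $\mathbb F_P$.

Call $u\in W$ *clean* if, for every $j\in S$, its component in $G_j$ contains no other world of $W$. By (1), the number of worlds in $W$ that are not clean is at most
$$\sum_{j\in S}\sum_{r,r'}\kappa_j(C_r,C_{r'})\le mK^2\Gamma P/T\le\eta P.$$

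**The blocks.** Fix distinct $\omega_1,\dots,\omega_k\in\mathbb F_P$. A *seed* is a pair $(a,b)\in\mathbb F_P^2$ with $a\notin\{0,\omega_1,\dots,\omega_k\}$. There are at least $P^2/2$ seeds. A seed defines bijections
$$\phi_r:\mathbb F_P\to C_r,\qquad \phi_r(z)=(a-\omega_r)z+\omega_rb.$$
The $P$ candidates $\{\phi_1(z),\dots,\phi_k(z)\}$ partition $W$. We keep those whose worlds are all clean. For every seed, at least $(1-\eta)P$ candidates are kept.

If $j\notin S$, then $G_j$ and its parameter $y$ do not change. If $j\in S$, each old component of $G_j$ contains at most one world of the kept blocks. Hence each new block joins $k$ different trees, and no tree is touched by two new blocks. In particular, $G_j$ remains a forest. It remains to choose a seed that preserves (1).

**Counting new pairs.** Fix $j\in S$ and a class $D$ that is still live after the step. For $u\in C_r$, let $f_{r,D}(u)$ be the number of worlds of $D$ in the old $G_j$-component of $u$ if $u$ is clean, and $0$ otherwise. Set $\mu_D=\alpha(y)$ if $D$ belongs to $c$, and $\mu_D=\beta(y)$ otherwise. In the first case $|C_r\cap D|=0$, and in the second $|C_r\cap D|=P/T$. So (1) gives
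$$\sum f_{r,D}\le\kappa_j(C_r,D)+|C_r\cap D|\le\mu_D\frac PT.\tag{2}$$
Clean worlds lie in different components, so we also have
$$\sum f_{r,D}^2\le|D|+\kappa_j(D,D)\le P+\Gamma P/T\le2P.\tag{3}$$

Two worlds become connected only if their old components are joined by a new block. Therefore $\kappa_j(D,D')$ increases by at most
$$\sum_{r\ne r'}\ \sum_z f_{r,D}(\phi_r(z))\,f_{r',D'}(\phi_{r'}(z)).\tag{4}$$

**Choosing the seed.** Let $\Delta=\eta P/(\Gamma T)^2$. Call a seed *good* if
$$\sum_z f_{r,D}(\phi_r(z))\,f_{r',D'}(\phi_{r'}(z))\le\mu_D\mu_{D'}\frac{P}{T^2}+\Delta\tag{5}$$
for all $j\in S$, all $r\ne r'$, and all classes $D,D'$ that remain live. There are at most $mK^2\Gamma^2T^2$ such conditions.

For $r\neq r'$, the map $\phi_{r'}\circ\phi_r^{-1}$ is $z\mapsto\xi z+\zeta$, where
$$\xi=1+\frac{\omega_r-\omega_{r'}}{a-\omega_r},\qquad
\zeta=\frac{ab\,(\omega_{r'}-\omega_r)}{a-\omega_r}.$$
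Here $\xi$ determines $a$, and then $\zeta$ determines $b$. Thus different seeds give different pairs $(\xi,\zeta)$. By (2), (3), and Lemma 3.5, each condition fails for at most $P^2\cdot4P/\Delta^2$ seeds. The number of seeds that are not good is therefore at most
$$P^2\cdot\frac{4mK^2\Gamma^6T^6}{\eta^2P}\le P^2\cdot\frac{4T^{12}}{T^{13}}<\frac{P^2}{2}.$$
So a good seed exists, and we find one by trying all seeds.

Since $\mu_D,\mu_{D'}\ge1/\Gamma$, the right side of (5) is at most $(1+\eta)\mu_D\mu_{D'}P/T^2$. For a good seed, (4) is thus at most $h_c\,\mu_D\mu_{D'}P/T$. The step increases $y$ by $h_c$. By Lemma 3.4(3), the right side of (1) increases by at least $h_c\,\mu_D\mu_{D'}P/T$ in each of its three cases. ∎

### 3.5 The Construction Finds the Required Design

**Proof of Theorem 3.3.** Perform all steps using Lemma 3.6. Different steps of a client use disjoint classes, so her blocks are disjoint. Property (a) is part of the invariant.

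For (b), we use $K/T\le\eta$ to obtain
$$\frac{k_c|\mathcal B_{c,S}|}{N}\ge(1-\eta)\frac{k_c}{T}\Big\lfloor\frac{x_{c,S}T}{k_c}\Big\rfloor\ge(1-\eta)(x_{c,S}-\eta)\ge x_{c,S}-\delta.$$

For (c), note that the classes of the dummy client are live at the end. Summing (1) over their $T^2$ ordered pairs bounds the number of connected pairs of distinct worlds by $(\Gamma-1)N$. The pairs $(u,u)$ contribute $N$ more.

There are at most $qT$ steps, each of which examines at most $P^2$ seeds. The two fields have polynomial size and can be constructed by exhaustive search. Hence the running time is polynomial. ∎

## 4 Social Welfare

With blocks of size two, Theorem 3.3 gives half of the LP value up to an error proportional to $\delta$. We recover this error through the set $Z$ of Lemma 3.2. This is possible because the bound in Theorem 3.3(c) does not depend on $\delta$.

**Theorem 4.1.** *There is a deterministic polynomial-time algorithm that, given value and demand oracles for subadditive agents, finds an allocation whose social welfare is at least half the value of the configuration LP.*

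**Proof.** Compute an optimal vertex $x$ by Fact 2.1, and let $s\le n+m$ be the size of its support. We may assume $\mathsf{LP}>0$. Giving all items to one agent is feasible, so $v_i(S)\le\mathsf{LP}$ for all $i$ and $S$.

Let $(i^*,S^*)$ maximize $x_{i,S}v_i(S)$. This product is at least $\mathsf{LP}/s$, and hence
$$x_{i^*,S^*}\ge1/s,\qquad v_{i^*}(S^*)\ge\mathsf{LP}/s.$$

Regard the agents as clients with block size $2$. Then $x$ is a feasible request system, and $\Gamma=3(n+1)$. Apply Theorem 3.3 with
$$\delta=\frac1{8s^4m\Gamma}.$$
The family $\mathcal B^*=\mathcal B_{i^*,S^*}$ has at least $(1/s-\delta)N/2\ge N/(4s)$ blocks.

Define a graph on $\mathcal B^*$ by joining two blocks if they lie in the same component of some $G_j$. These blocks are disjoint. Representing each by one of its worlds, property (c) gives $\sum_{B\in\mathcal B^*}(\deg B+1)\le m\Gamma N$. The minimum-degree greedy algorithm finds an independent set $Z$ that meets Turán's bound:
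$$|Z|\ge\frac{|\mathcal B^*|^2}{\sum_B(\deg B+1)}\ge\frac{N}{16s^2m\Gamma}.$$

Apply Lemma 3.2 with this set $Z$. For every block $\{u,u'\}\in\mathcal B_{i,S}$, subadditivity and monotonicity give
$$v_i(A_i^u)+v_i(A_i^{u'})\ge v_i(S).$$
For a block in $Z$, the left side is at least $2v_i(S)$. Since the blocks of each agent are disjoint,
$$
\begin{aligned}
\frac1N\sum_{u\in U}\sum_iv_i(A_i^u)
&\ge\frac1N\sum_{i,S}|\mathcal B_{i,S}|\,v_i(S)+\frac{|Z|}{N}\,v_{i^*}(S^*)\\
&\ge\frac{\mathsf{LP}}2-\frac{\delta s\,\mathsf{LP}}2+\frac{\mathsf{LP}}{16s^3m\Gamma}
=\frac{\mathsf{LP}}2.
\end{aligned}
$$
We evaluate all $N$ allocations by value queries and return the best one. ∎

## 5 Nash Social Welfare

**Theorem 5.1.** *There is a deterministic polynomial-time algorithm that, given value and demand oracles for subadditive agents, finds a 53-approximation of the Nash social welfare.*

The algorithm reserves one item per agent, allocates the other items fractionally, rounds, and finally reassigns the reserved items. This outline comes from [10, 12] and was applied to subadditive agents in [5]. The new part is the rounding in Phase 3. The proofs of Lemmas 5.2 and 5.3 are in Appendix B.

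Fix $\epsilon=1/200$. We may assume that the optimum is positive, since otherwise every allocation is optimal.

### 5.1 Phase 1: Reserving a Matching

By subadditivity, every bundle of an optimal allocation contains an item of positive value to its owner. So some injection $\tau:[n]\to M$ has $\prod_iv_i(\tau(i))>0$. Compute an injection $\tau$ that maximizes this product, which is an assignment problem. Let
$$H=\tau([n]),\qquad M'=M\setminus H,\qquad \nu_i=\max_{j\in M'}v_i(j),$$
where $\nu_i=0$ if $M'$ is empty.

The following rematching lemma is essentially that of [9]. It lets us treat every agent as if she were guaranteed the value $\nu_i$.

**Lemma 5.2.** *For all numbers $b_1,\dots,b_n\ge0$ and every bijection $\pi:[n]\to H$, there is a bijection $\rho:[n]\to H$ such that*
$$\prod_i\max\{b_i,v_i(\rho(i))\}\ge\prod_i\max\{b_i,\nu_i,v_i(\pi(i))\}.$$

### 5.2 Phase 2: A Fractional Allocation

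Let $I=\{i:\nu_i>0\}$. Agents outside $I$ have value zero for $M'$. For a fractional allocation $x$ of $M'$ to the agents in $I$, define
$$V_i(x)=\nu_i+\sum_Sx_{i,S}v_i(S).$$
Subadditivity gives $\nu_i\le V_i(x)\le(m+1)\nu_i$.

**Lemma 5.3.** *In deterministic polynomial time, one can compute a fractional allocation $x$ of $M'$ to $I$ such that every fractional allocation $x'$ of $M'$ to $I$ satisfies*
$$\sum_{i\in I}\frac{V_i(x')}{V_i(x)}\le(1+\epsilon)n.$$

Fix this $x$. Write $V_i=V_i(x)$ for $i\in I$, and set $V_i=0$ for $i\notin I$.

### 5.3 Phase 3: Rounding

We cut bundles into smaller ones by bag filling. This device is used for additive and XOS valuations by Ghodsi et al. [11], and a similar splitting appears in [5].

**Observation 5.4.** *Let $S\subseteq M'$ and $\theta>0$. With value queries, we can find at least $(v_i(S)-\theta)/(\theta+\nu_i)$ disjoint subsets of $S$, each worth at least $\theta$ to agent $i$.*

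**Proof.** Put the items of $S$ into a bag one at a time, and start a new bag whenever the value reaches $\theta$. Each completed bag is worth less than $\theta+\nu_i$, and the remainder is worth less than $\theta$. If $r$ bags are completed, subadditivity gives $v_i(S)\le r(\theta+\nu_i)+\theta$. ∎

**Lemma 5.5.** *In deterministic polynomial time, one can compute disjoint sets $R_1,\dots,R_n\subseteq M'$ and integers $\ell_i\ge0$ such that $\sum_i\ell_i\le(1+\epsilon)n$ and*
$$\max\{v_i(R_i),\nu_i\}\ge\frac{V_i}{12\cdot4^{\ell_i}}\qquad\text{for every agent } i.$$

**Proof.** For $t\ge1$, let $w_{i,t}=V_i/(3\cdot4^t)$. Create a client $(i,t)$ with block size $2^t$ whenever $\nu_i<w_{i,t}$. This condition implies $3\cdot4^t<m+1$, so the number of clients and their block sizes are polynomial. If there are no clients, take $R_i=\emptyset$ and $\ell_i=0$ for all $i$.

To define the requests of $(i,t)$, write $w=w_{i,t}$. Apply Observation 5.4 with $\theta=2w$ to every $S$ with $x_{i,S}>0$, and give each resulting bag the weight $x_{i,S}$. The total weight of the bags is at least
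$$\frac{V_i-\nu_i-2w}{2w+\nu_i}\ge\frac{V_i-3w}{3w}=4^t-1.$$
Normalize the weights to sum to one, adding up the weights of identical bags. These are the requests of $(i,t)$.

Bags cut from the same set are disjoint. Hence, for every item $j$,
$$\lambda_{(i,t),j}\le\frac{2^t-1}{4^t-1}\sum_{S\ni j}x_{i,S}\le2^{-t}\sum_{S\ni j}x_{i,S}.$$
Summing over $t$ and $i$ shows that the request system is feasible. Let $s$ be its total number of requests. Apply Theorem 3.3 with $\delta=\epsilon/s$, and then Lemma 3.2 with $Z=\emptyset$.

Say that client $(i,t)$ *fails* in world $u$ if $v_i(A^u_{(i,t)})<w_{i,t}$. Her bundles in any two worlds of one of her blocks cover a bag worth at least $2w_{i,t}$. So she fails in at most one world of each block, and she has at most $2^{-t}N$ blocks.

The weights of each client sum to one. By property (b), at most $s\delta N=\epsilon N$ client–world pairs therefore have the world outside all blocks of the client. Thus the average number of failing clients per world is at most
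$$n\sum_{t\ge1}2^{-t}+\epsilon\le(1+\epsilon)n.$$

Choose a world $u$ with the fewest failing clients. Let $R_i=\bigcup_tA^u_{(i,t)}$, and let $\ell_i$ be the number of clients $(i,t)$ that fail in $u$. For some $t\le\ell_i+1$, the client $(i,t)$ either does not exist or does not fail. In the first case $\nu_i\ge w_{i,t}$, and in the second $v_i(R_i)\ge w_{i,t}$. Finally, $w_{i,t}\ge V_i/(12\cdot4^{\ell_i})$. ∎

### 5.4 Phase 4: Reassigning the Reserved Items

Compute a bijection $\rho^*:[n]\to H$ that maximizes $\prod_iv_i(R_i\cup\{\rho^*(i)\})$, and output $A_i=R_i\cup\{\rho^*(i)\}$.

**Proof of Theorem 5.1.** All four phases run in deterministic polynomial time. Let $(O_1,\dots,O_n)$ be an optimal allocation. Whenever $O_i\cap H\neq\emptyset$, let $\pi(i)$ be agent $i$'s most valuable item in this set. Extend $\pi$ to a bijection from $[n]$ to $H$, and define
$$W_i=\max\{V_i/12,\ v_i(\pi(i))\}.$$
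By subadditivity,
$$v_i(O_i)\le v_i(O_i\cap M')+|O_i\cap H|\cdot v_i(\pi(i)).\tag{6}$$
Each $W_i$ is positive. This is clear for $i\in I$. For $i\notin I$ it follows from (6), since $v_i(O_i)>0$ and $v_i(O_i\cap M')=0$.

Apply Lemma 5.3 to the allocation $(O_i\cap M')_{i\in I}$. Together with (6), it gives
$$\sum_i\frac{v_i(O_i)}{W_i}\le12\sum_{i\in I}\frac{v_i(O_i\cap M')}{V_i}+|H|\le(13+12\epsilon)n.$$
By the inequality of arithmetic and geometric means,
$$\prod_iv_i(O_i)\le(13+12\epsilon)^n\prod_iW_i.$$

On the other hand, use the choice of $\rho^*$, Lemma 5.2 with $b_i=v_i(R_i)$, and Lemma 5.5:
$$\prod_iv_i(A_i)\ge\prod_i\max\{v_i(R_i),\nu_i,v_i(\pi(i))\}\ge\prod_i\frac{W_i}{4^{\ell_i}}\ge4^{-(1+\epsilon)n}\prod_iW_i.$$
The approximation factor is therefore at most $(13+12\epsilon)\,4^{1+\epsilon}<53$. ∎

## A Omitted Proofs of Section 3

**Proof of Lemma 3.4.** The function $\lambda\mapsto\lambda/(1+\lambda)$ is increasing and concave. Since $Y_c\le(1+\eta)\lambda_{c,j}$ and $\sum_c\lambda_{c,j}\le1$,
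$$\sum_{c=1}^q\frac{Y_c}{1+Y_c}\le(1+\eta)\sum_{c=1}^q\frac{\lambda_{c,j}}{1+\lambda_{c,j}}\le(1+\eta)\frac q{q+1}\le1-\frac3\Gamma+\eta\le1-\frac2\Gamma.$$
Hence $1/\Gamma\le1/\chi_c\le1-1/\Gamma$ for all $c\le q+1$. In particular, $\chi_c-1\ge1/\Gamma$.

For $0\le y\le Y_c$, we have
$$\frac{1-(\chi_c-1)y}{\chi_c(1+y)}=\frac1{\chi_c}-\frac y{1+y}\ge\frac1{\chi_{c+1}}\ge\frac1\Gamma,$$
and the first inequality is an equality at $y=Y_c$. So the denominators are positive, $\gamma(y)\le\Gamma$, and $\gamma(Y_c)=\chi_{c+1}$. The remaining claims in parts 1 and 2 follow directly from the formulas.

Differentiation gives $\alpha'=\alpha^2$, $\beta'=\alpha\beta$, and $\gamma'=\beta^2$. These derivatives are positive and increasing, which proves part 3. ∎

**Proof of Lemma 3.5.** Choose $(\xi,\zeta)$ uniformly at random. The values $\xi z+\zeta$, for $z\in\mathbb F_P$, are uniform and pairwise independent. The sum in the statement therefore has mean $(\sum f)(\sum g)/P$ and variance at most $(\sum f^2)(\sum g^2)/P\le4P$. Chebyshev's inequality gives the claim. ∎

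## B Omitted Proofs of Section 5

**Proof of Lemma 5.2.** Partition the agents into three sets:
$$X=\{i:\nu_i>\max\{b_i,v_i(\pi(i))\}\},\qquad Y=\{i\notin X:b_i\ge v_i(\pi(i))\},$$
and the set $Z$ of all remaining agents. The factor of agent $i$ on the right side of the lemma is $\nu_i$ for $i\in X$, $b_i$ for $i\in Y$, and $v_i(\pi(i))$ for $i\in Z$.

Consider the permutation $\sigma=\pi^{-1}\circ\tau$ of the agents. From each $i_0\in X$, follow $\sigma$ for as long as the next agent lies in $Z$. This gives a path $i_0,i_1,\dots,i_r$, with $r\ge 0$, such that $\pi(i_t)=\tau(i_{t-1})$ for $1\le t\le r$. Since $\sigma$ is a permutation, these paths are disjoint. Let $D$ be their union.

For one such path, modify $\tau$ by giving $i_0$ her best item in $M'$ and giving $\pi(i_t)$ to $i_t$ for $1\le t\le r$. The result is again an injection. Since $\tau$ has maximum and positive product,
$$\prod_{t=0}^rv_{i_t}(\tau(i_t))\ge\nu_{i_0}\prod_{t=1}^rv_{i_t}(\pi(i_t)).\tag{7}$$

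Set $\rho(i)=\tau(i)$ for $i\in D$, and $\rho(i)=\pi(i)$ for $i\in Z\setminus D$. These items are distinct: if $\tau(i)=\pi(i')$ with $i\in D$ and $i'\in Z$, then $i'=\sigma(i)\in D$. Assign the remaining items of $H$ to the agents of $Y$ arbitrarily.

Each agent outside $D$ now has a factor on the left side at least as large as her factor on the right side. For the agents in $D$, multiply (7) over all paths. ∎

**Proof of Lemma 5.3.** We apply the Frank–Wolfe method to $\Phi(x)=\sum_{i\in I}\ln V_i(x)$, starting from $x=0$.

Given $x$, use Fact 2.1 with the valuations $v_i/V_i(x)$ on $M'$ to find a vertex $x'$ that maximizes $\sum_{i\in I}V_i(x')/V_i(x)$. Demand queries to these valuations are simulated by scaling the prices and pricing every item of $H$ above $v_i(M)$. If the maximum is at most $(1+\epsilon)n$, stop. Otherwise, replace $x$ by $(1-\vartheta)x+\vartheta x'$, where $\vartheta=\epsilon/(2m^2)$.

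In the latter case, the numbers $z_i=V_i(x')/V_i(x)-1$ lie in $[-1,m]$, and their sum exceeds $\epsilon n$. Since $\ln(1+t)\ge t-t^2$ for $t\ge-1/2$, the potential increases by
$$\sum_{i\in I}\ln(1+\vartheta z_i)\ge\vartheta\epsilon n-\vartheta^2m^2n=\frac{\epsilon^2n}{4m^2}.$$
Its total increase is at most $n\ln(m+1)$, so there are at most $4m^2\ln(m+1)/\epsilon^2$ updates.

Every vertex $x'$ has support size and bit length polynomial in $n$ and $m$, regardless of the objective. Hence the support size and bit length of $x$ remain polynomial throughout. ∎
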